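\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Sq}{\mathrm{Sq}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\EI}{\mathrm{EI}}
\theoremstyle{definition}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}{Corollary}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{rem}{Remark}[section]

\title[Double disk bundles and isoparametric foliations]{Double disk bundles and isoparametric foliations of homogeneous spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Isoparametric foliation, double disk bundle, symmetric space, cohomogeneity one action, Steenrod operations.}

\begin{document}

\begin{abstract}
We determine which simply connected compact symmetric spaces, and which simply connected compact homogeneous spaces of positive Euler characteristic, carry an isoparametric foliation for some Riemannian metric. They are exactly the ones that fibre over a symmetric space with a cohomogeneity one action. The others are not even homotopy equivalent to a union of two disk bundles. Among them are $E_7$, $E_6/PSp(4)$, a Hermitian symmetric space, and a non-negatively curved manifold of dimension $36$. The proof studies the action of the loop space on the homotopy fibres of the focal submanifolds, rationally and at the primes $2,3,5,7$.
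\end{abstract}

\maketitle

\section{Introduction}

A non-constant smooth function $f$ on a Riemannian manifold is \emph{isoparametric} if $|\nabla f|^2$ is a smooth function of $f$ and $\triangle f$ is a continuous function of $f$. Its level sets form an \emph{isoparametric foliation}. M\"unzner (\cite{Mu}) for spheres, and Wang (\cite{Wa}) in general, showed that the regular levels are tubes around the two extreme ones. So a closed simply connected manifold with such a foliation is a \emph{double disk bundle}: the union of two linear disk bundles over closed manifolds, glued along their boundaries. Conversely, Qian and Tang (\cite{QT}) showed that a simply connected double disk bundle has an isoparametric foliation for a suitable metric.

Tang, Xie and Yan (\cite{TXY}) obtained manifolds with both an isoparametric foliation and positive scalar curvature by doubling the halves of a sphere, and related their construction to cohomogeneity one actions. Behind such constructions stands the question ``Which manifolds carry an isoparametric foliation at all?'' Grove's double soul conjecture (\cite{Gr}) predicts that all closed simply connected manifolds of non-negative sectional curvature do. The most classical of these manifolds are the compact Lie groups, the symmetric spaces and the flag manifolds.

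Grove and Halperin (\cite{GH}) described the rational homotopy theory of double disk bundles. DeVito, Galaz-Garc\'ia and Kerin (\cite{DGK}) studied them in low dimensions, and found decompositions of all the positively curved manifolds known at that time. For Lie groups they left open the cases $E_7$ and $E_8$. Rational spheres are treated in \cite{DK}, and DeVito (\cite{De}) showed that the conjecture fails without simple connectivity. For symmetric spaces, examples come from Kollross's classification (\cite{Ko}), which contains the following statement.

\medskip\noindent
\textbf{Theorem}\,\,{\itshape A simply connected compact irreducible symmetric space has an isometric action of cohomogeneity one unless it is $E_7$, $E_8$, or of type $\EI$, $\mathrm{EV}$, $\mathrm{EVI}$, $\mathrm{EVII}$, $\mathrm{EVIII}$ or $\mathrm{EIX}$.}
\medskip

We will show that, for the spaces considered here, these actions account for every space that has an isoparametric foliation, whatever the metric.

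Recall that $\EI=E_6/PSp(4)$, and that the last five types are quotients of $E_7$ or $E_8$ by subgroups of maximal rank. Recall also that a simply connected compact homogeneous space of positive Euler characteristic is a product of spaces $G/H$, with $G$ simple and $H$ a proper connected subgroup of maximal rank (\emph{cf.} \cite{BS}). We write $A_2^2\subset F_4$ and $A_2^3\subset E_6$ for the connected subgroups of maximal rank that are locally isomorphic to $SU(3)^2$ and $SU(3)^3$. Our main result is:

\begin{thm}\label{main}
Let $M=M_1\times\cdots\times M_r$ be compact and simply connected, where each $M_i$ is an irreducible symmetric space, or a quotient of a simple Lie group by a proper subgroup of maximal rank. The following are equivalent.
\begin{enumerate}
\item $M$ has an isoparametric foliation for a normal homogeneous metric.
\item $M$ has an isoparametric foliation for some metric.
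\item $M$ is homotopy equivalent to a double disk bundle.
\item $M$ fibres over a symmetric space with a cohomogeneity one action.
\item At least one $M_i$ is not among
$$E_7,\quad E_8,\quad E_7/H,\quad E_8/H,\quad \EI,\quad F_4/A_2^2,\quad E_6/A_2^3,$$
where $H$ runs through the subgroups of maximal rank.
\end{enumerate}
\end{thm}

\begin{cor}\label{sym}
A simply connected compact symmetric space is a double disk bundle if and only if it has an isometric action of cohomogeneity one.
\end{cor}

\begin{cor}\label{groups}
A non-trivial compact connected Lie group is a double disk bundle if and only if its Lie algebra is not a sum of copies of $\mathfrak e_7$ and $\mathfrak e_8$.
\end{cor}

These statements rest on the following non-existence theorem.

\begin{thm}\label{five}
No product of copies of the five spaces
$$F_4/A_2^2,\qquad \EI,\qquad E_6/A_2^3,\qquad E_7,\qquad E_8$$
is homotopy equivalent to a double disk bundle.
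\end{thm}

\begin{rem}
The five spaces have dimensions $36$, $42$, $54$, $133$ and $248$, and they have non-negative sectional curvature. Thus the double soul conjecture fails already in dimension $36$. It also fails for the Hermitian symmetric space $\mathrm{EVII}$. Since $36$ and $133$ are coprime, it fails in every sufficiently large dimension. We do not know whether $36$ is the least possible dimension.
\end{rem}

The plan of the proof is as follows. A decomposition of $G/H$ determines a primitive cohomology class $\omega$ on the loop space $\Omega G$. Compactness of the focal submanifolds forces $\omega$ to be non-zero modulo every prime, apart from a modification at $2$ when a normal bundle is non-orientable. Reduced powers then leave four possible degrees for $\omega$. In those degrees we express $\omega$ through a relation among Thom classes and compare it with the cohomology rings of $G$ and $G/H$. In a product, different primes may detect $\omega$ on different factors, so the five spaces have to be treated together.

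\section{Geometry of double disk bundles}

In this section we deduce Theorem \ref{main} and its corollaries from Theorem \ref{five}. We use two standard facts (\emph{cf.} \cite[\S3]{DGK}). A closed cohomogeneity one manifold with finite fundamental group is a double disk bundle. A closed manifold which fibres over a double disk bundle is again one.

\begin{proof}[Proof of Theorem \ref{main}]
The implications $(1)\Rightarrow(2)\Rightarrow(3)$ and $(4)\Rightarrow(3)$ follow from the facts already recalled.

If (5) fails, then $M$ is the base of a principal bundle whose total space is a product as in Theorem \ref{five}. Pull this bundle back to a double disk bundle homotopy equivalent to $M$. The total space contradicts Theorem \ref{five}. So $(3)\Rightarrow(5)$.

Now let $M_i$ be outside the list in (5). We claim that it fibres homogeneously over a symmetric space $S$ with a cohomogeneity one action. If $M_i$ is symmetric, take $S=M_i$. Otherwise $M_i=G/H$ with $H$ of maximal rank and $G\neq E_7,E_8$. By Borel and de Siebenthal (\cite{BS}), a maximal connected subgroup containing $H$ is either symmetric or one of
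$$SU(3)\subset G_2,\qquad A_2^2\subset F_4,\qquad A_2^3\subset E_6.$$
In the first of these three cases take $S=S^6$. In the other two, $H$ is a proper subgroup of maximal rank of $A_2^j$, so its centre contains a circle. It therefore centralizes an involution of the adjoint group, and again lies in a symmetric subgroup $K$ of maximal rank. Kollross's theorem applies to $S=G/K$, because $PSp(4)$ does not have maximal rank in $E_6$. This proves the claim, and (4).

The orbits in $S$ are the levels of an isoparametric function. For normal metrics, $M\to S$ is a Riemannian submersion with totally geodesic fibres. Pulling back functions commutes with $|\nabla\cdot|^2$ and $\triangle$, which gives (1).
\end{proof}

Corollary \ref{sym} follows, since a cohomogeneity one action on one factor can be combined with transitive actions on the others. For Corollary \ref{groups}, if the Lie algebra is a sum of copies of $\mathfrak e_7$ and $\mathfrak e_8$, apply Theorem \ref{five} to the universal cover. Otherwise the group fibres over a circle or over an adjoint simple group with a cohomogeneity one action.

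\section{Topology of double disk bundles}

This section proves Theorem \ref{five}. We first need a notion of decomposition that can be pulled back along any map.

A \emph{splitting} of a simply connected space $X$ of finite type is a homotopy equivalence of $X$ with the double mapping cylinder of a diagram of connected spaces
$$B_+\longleftarrow L\longrightarrow B_-,$$
where $L\to B_\pm$ is equivalent over $B_\pm$ to the sphere bundle of a vector bundle $\nu_\pm$. We denote the ranks of $\nu_+,\nu_-$ by $k+1,l+1$, require $1\le k\le l$, and put $N=k+l$. A simply connected double disk bundle has a splitting in which $B_\pm$ are closed manifolds (\cite[Propositions 4.1, 4.2]{DGK}).

Let $F,F_\pm$ be the homotopy fibres of $L,B_\pm\to X$. By Mather's cube theorem (\cite{Ma}), a splitting pulls back along any map $Y\to X$ of simply connected spaces, and the diagram $F_+\leftarrow F\to F_-$ is unchanged. In particular, the double mapping cylinder of this diagram is contractible.

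With coefficients over which $\nu_\pm$ are oriented, we have Thom isomorphisms
\begin{equation}\label{thom}
H^j(X,B_-)\cong H^{j-k-1}(B_+),\qquad H^j(X,B_+)\cong H^{j-l-1}(B_-).
\end{equation}
Let $u_+\in H^{k+1}(X)$ and $u_-\in H^{l+1}(X)$ be the images of the Thom classes. Since $B_+\to X$ is $l$-connected, a Steenrod operation $\theta$ of degree $i$ satisfies
\begin{equation}\label{steenrod}
\theta u_+\in u_+\cdot H^i(X)\qquad\text{if } i<l .
\end{equation}
Applied to the contractible cylinder, (\ref{thom}) shows that $H^*(F_+)$ is free, with one generator $s_j$ in each of the degrees
$$j=0,\ l,\ N,\ N+l,\ 2N,\ \dots$$
The same holds for $F_-$ with $k$ in place of $l$.

The loop space $\Omega X$ acts on $F_\pm$. Let $I_\pm(X;R)\subset H^*(\Omega X;R)$ be the image of $H^*(F_\pm;R)$ under the orbit map, and let $\bar s_j$ be the image of $s_j$. We call $I_\pm$ \emph{trivial} if it vanishes in positive degrees. Write $\sigma$ for the cohomology suspension. We will use these properties freely.
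\begin{itemize}
\item $I_\pm$ is a subalgebra closed under Steenrod operations. For a pulled back splitting, $I_\pm(Y)$ is the image of $I_\pm(X)$.
\item Over a field, the coproduct maps $I_\pm$ into $H^*(\Omega X)\otimes I_\pm$. Hence the elements of $I_\pm$ of lowest positive degree are primitive.
\item If $z\in H^*(X)$ vanishes on $B_\pm$, then $\sigma z\in I_\pm$. In particular $\sigma u_+\in I_-$, and $\bar s_l=\pm\sigma u_-$.
\end{itemize}

We recall the theorem of Grove and Halperin (\cite{GH}) together with \cite[Theorem 4.11]{DGK}; the full table is reproduced in \cite[\S2]{DK}.

\medskip\noindent
\textbf{Theorem}\,\,{\itshape Let $X$ be a simply connected double disk bundle. Then $H^*(F;\Q)=A\otimes\Q[w]$, where $A$ is finite-dimensional and $w$ has even degree $d$. The connecting map $\pi_{d+1}(X)\otimes\Q\to\pi_d(F)\otimes\Q$ is non-zero, and hence so is $H^d(F;\Q)\to H^d(\Omega X;\Q)$. If $d\notin\{4,6,12,24\}$, the splitting has one of the following types:
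\begin{enumerate}
\item[(I)] $d=N$;
\item[(II)] $N$ is odd and $d=2N$;
\item[(III)] $k=l=d$;
\item[(IV)] $k=l\in\{2,4\}$ and $d=2N$; for $k=4$, $A=\Q[x,y]/(x^2+y^2,x^4)$ with $x,y$ of degree $4$;
\item[(V)] $k=1$, $l\ge3$ is odd, $d=2N$, and $\nu_-$ is not orientable.
\end{enumerate}
Apart from $\nu_-$ in type {\rm (V)}, the bundles in this list are orientable.}
\medskip

One of these cases can be discarded at once, using a dihedral symmetry of the kind exploited by M\"unzner.

\begin{lem}\label{four}
Type (IV) with $k=l=4$ does not occur.
\end{lem}

\begin{proof}
The cohomology of $F$ is torsion-free, and in positive degrees it is $H^*(F_+)\oplus H^*(F_-)$. Let $y_\pm$ generate $H^4(F_\pm;\Z)$. Let $\partial_\pm$ be integration along the fibres of $F\to F_\pm$, oriented so that $\partial_\pm y_\mp=1$. The antipodal map $\tau_\pm$ of this sphere bundle has invariants $H^*(F_\pm)$, and
$$\tau_+y_-=my_+-y_-,\qquad \tau_-y_+=ny_--y_+$$
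for some integers $m,n$. On $H^4(F;\Z)$ the map $\rho=\tau_+\tau_-\ne1$ has determinant $1$ and trace $mn-2$.

Now $\rho$ is an automorphism of $A\otimes\mathbb C\cong\mathbb C[z,z']/(zz',z^4+z'^4)$, so $\rho^8=1$ on $H^4$. As an element of $SL_2(\Z)$ it has order $2$ or $4$. If $\rho=-1$, then $m=n=0$. Both $y_+^2$ and $y_-^2$ are then invariant under $\tau_+$ and $\tau_-$, hence zero, whereas $A$ has only one quadratic relation. So $mn=2$, and $\rho^2$ acts as $-1$ on $H^4$ and as $+1$ on $H^8$.

Consequently $\PP^1$ vanishes on $H^4(F;\F_3)$, and $y_-^3=-\PP^1\PP^1y_-=0$ mod $3$. On the other hand, $y_-\cdot\tau_+y_-\in H^*(F_+)$ gives
$$\partial_+y_-^2=my_+,\qquad \partial_+y_-^3=m^2y_+^2-my_+y_-+y_-^2 .$$
Likewise $\partial_-y_+^2=ny_-$. Thus $\partial_+\partial_-\partial_+y_-^3=m(mn-1)=m$, which is prime to $3$. This is a contradiction.
\end{proof}

\subsection{The class $\omega$}

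Let $G$ be a simply connected compact Lie group. By Bott (\cite{Bo}), $H_*(\Omega G;\Z)$ is a finitely generated commutative ring, torsion-free and concentrated in even degrees. The ring $H^*(\Omega G;\Q)$ is polynomial on primitive classes, whose degrees are twice the exponents of $G$.

Suppose that $G$ has a splitting coming from a homotopy equivalence with a double disk bundle. Nilpotent classes of $F$ restrict to zero in $H^*(\Omega G;\Q)$. So $w$ restricts to a non-zero primitive class, again denoted by $w$, and
\begin{equation}\label{rational}
I_\pm(G;\Q)\subset\Q[w],\qquad d/2\ \text{is an exponent of } G .
\end{equation}

\begin{prop}\label{omega}
Assume that this splitting has one of the types (I)--(V), and let $p$ be a prime.
\begin{enumerate}
\item[(a)] In types (I)--(IV), $I_\pm(G;\Z)$ and $I_\pm(G;\F_p)$ vanish in degrees not divisible by $d$.
\item[(b)] If $w$ restricts to zero on $\Omega G_i$ for a factor $G_i$, then $I_+(G_i;\F_p)$ is trivial.
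\item[(c)] $I_+(G;\F_p)$ is infinite-dimensional.
\item[(d)] In type (V) assume that $p$ is odd. Let $\omega\in H^d(\Omega G;\Z_{(p)})$ be the image of a generator of $H^d(F_+;\Z_{(p)})$. Then $\omega\ne0$ mod $p$, after exchanging $+$ and $-$ if necessary in type (III). If $p\ge5$, then $\PP^1\omega=0$.
\end{enumerate}
\end{prop}

\begin{proof}
Put $\Lambda=H_*(\Omega G)$. When $\nu_\pm$ are oriented over the coefficients, the Thom isomorphisms for the contractible cylinder give
\begin{equation}\label{period}
H_j(F_+)\cong H_{j+k}(F_-),\qquad H_j(F_-)\cong H_{j+l}(F_+)\qquad(j\ge0).
\end{equation}
They commute with the action of $\Lambda$, since the Thom classes are pulled back from the bundles over $B_\pm$.

Consider type (V) with $2$ inverted, and let $\mathcal O$ be the orientation system of $\nu_-$. As $F_+$ is simply connected, $\mathcal O$ has monodromy $-1$ on the circle fibres of $F\to F_+$. So $H_*(F;\mathcal O)=0$. The Gysin and Thom isomorphisms of $\nu_-$ then give $\Lambda$-linear isomorphisms
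$$H_j(F_-)\cong H_{j+l+1}(F_-;\mathcal O)\cong H_{j+2l+1}(F_+).$$
Thus (\ref{period}) holds with $2l+1$ in place of $l$.

It follows that $H^*(F_\pm;\Z_{(p)})$ is free, except in type (V) with $p=2$. In that case the even-degree classes of $H^*(F_+;\F_2)$ still lift to $\Z_{(2)}$, because they lie in degrees $jN$ and $H^{jN+1}(F_+;\F_2)=0$. Since the cohomology of $\Omega G$ is torsion-free and even, (a) and (b) follow from (\ref{rational}).

(c) Use coefficients $\F_p$. The map $F_+\to B_+$ is a principal $\Omega G$-fibration over a finite complex, and $\Lambda$ is Noetherian. The skeletal filtration therefore shows that $H_*(F_+)$ is a finitely generated $\Lambda$-module. By (\ref{period}) it has a $\Lambda$-linear periodicity of some degree $D$, and each $H_{jD}(F_+)$ is one-dimensional.

Suppose that $I_+$ is finite-dimensional. Then for some $n$, all elements of $\Lambda$ of degree at least $n$ annihilate $H_0(F_+)$. By periodicity they annihilate every $H_{jD}(F_+)$. Now $H_{jD}(F_+)$ is spanned by a monomial in the algebra generators of $\Lambda$, applied to one of finitely many module generators. For large $j$ this monomial is divisible by $y^{nD}$ for some algebra generator $y$. Then $H_{jD}=y^{nD}H_{j'D}=0$ for some $j'$, a contradiction.

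(d) Scale $w$ so that it is defined over $\Z_{(p)}$ and non-zero mod $p$. Write $\omega=cw$. In type (III) let $c'w$ be the corresponding class for $F_-$; otherwise put $c'=c$. Choose generators $e_j\in H_{jd}(F_+;\Z_{(p)})$ compatibly with (\ref{period}), and let $\omega_j\in H^{jd}(\Omega G;\Z_{(p)})$ be the images of the dual classes.

Take $y\in\Lambda_d\otimes\Q$ with $\langle w,y\rangle=1$. By $\Lambda$-linearity, $ye_j=ce_{j+1}$ for even $j$ and $ye_j=c'e_{j+1}$ for odd $j$. Since $\omega_j\in\Q w^j$ and $\langle w^j,y^j\rangle=j!$, we obtain
$$\omega_j=c^{\lceil j/2\rceil}\,c'^{\,\lfloor j/2\rfloor}\,\frac{w^j}{j!}.$$
The reductions of these classes span $I_+(G;\F_p)$. The exponent of $p$ in $j!$ is at most $(j-1)/(p-1)$. So (c) shows that $p$ does not divide both $c$ and $c'$, and that it divides neither if $p\ge5$.

In the latter case the coproduct of $\omega_j$, $j\geq2$, contains a unit multiple of $\omega_1\otimes\omega_{j-1}$. By induction, $\omega_j$ is non-zero and not primitive mod $p$. But $\PP^1\omega$ is a primitive element of $I_+$ of degree greater than $d$. Hence it is zero.
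\end{proof}

\subsection{Relations among Thom classes}

Fix a field $\F$ of coefficients. A \emph{relation} in $X$ is a tensor $r=\sum a_i\otimes b_i$ of classes of positive degree with $\sum a_ib_i=0$. Choose representing cocycles, a cochain $c$ on $X$, and cochains $\beta_i,\gamma$ on the based path space with
$$\delta c=\sum a_ib_i,\qquad \delta\beta_i=b_i,\qquad \delta\gamma=c-\sum(-1)^{|a_i|}a_i\beta_i .$$
The restriction of $\gamma$ to $\Omega X$ is a cocycle. Its class defines a coset $\langle r\rangle$ of $\operatorname{im}\sigma$.

This is the standard map on $\mathrm{Tor}_2^{H^*(X)}(\F,\F)$ given by the Eilenberg--Moore spectral sequence (\emph{cf.} \cite{Sm}). It depends only on the image of $r$ in $\widetilde H^*(X)\otimes_{H^*(X)}\widetilde H^*(X)$. By multiplicativity of the spectral sequence, it takes a commutator $a\otimes b-(-1)^{|a||b|}b\otimes a$ to $\pm\sigma a\cdot\sigma b$.

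\begin{lem}\label{model}
Let $X$ have a splitting with $\nu_\pm$ orientable over $\F$, and let $K$ be the kernel of $H^*(X)\to H^*(B_+)$. Up to non-zero scalars, the following hold.
\begin{enumerate}
\item[(a)] $\bar s_N\in\langle u_+\otimes u_-\rangle$.
\item[(b)] Suppose that $u_+=0$. Then there is $a\in H^{N+1}(X)$ such that $K$ agrees with the ideal $(u_-,a)$ in degrees $\le N+l$, and
$$\bar s_N=\sigma a,\qquad \bar s_{2N}\in\langle a'\otimes a+b\otimes u_-\rangle$$
for some $a'\in K^{N+1}$ and $b\in H^*(X)$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $R$ be the normalized cochain algebra of $X$, formed with simplices whose $1$-skeleton is at the base point. Make $B_+\to X$ a fibration. By the Eilenberg--Moore theorem, the minimal semifree $R$-model of $C^*(B_+)$ has the form $Q=R\otimes H^*(F_+)$ (\emph{cf.} \cite[\S\S6,7]{FHT}). It has a basis $v_0=1,v_1,v_2,\dots$ restricting to $s_0,s_l,s_N,\dots$, and
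$$\delta v_j=\sum_{i<j}\alpha_{ji}v_i,\qquad \alpha_{ji}\in R^{>0}.$$

The class $[\alpha_{10}]$ spans $K^{l+1}=\F u_-$. The isomorphisms (\ref{thom}) are induced by maps of $R$-modules. So $Q/Rv_0$ is a shifted model of $C^*(B_-)$, in which $v_1$ represents a non-zero multiple of $1$. In turn, $Q/(Rv_0+Rv_1)$ is a shifted model of $C^*(B_+)$, and so on. Hence each of $[\alpha_{21}]$ and $[\alpha_{43}]$ spans $\F u_+$.

The path space maps to $B_+$ over $X$, inducing the orbit map on fibres. Pulling back the equations for $\delta v_1$ and $\delta v_2$ gives (a).

If $u_+=0$, add to $v_2$ a multiple of $v_1$, and to $v_4$ a multiple of $v_3$, so that $\alpha_{21}=\alpha_{43}=0$. Then
$$\delta v_1=\alpha_{10},\qquad \delta v_2=\alpha_{20},\qquad \delta v_4=\alpha_{42}v_2+\alpha_{41}v_1+\alpha_{40}.$$
Put $a=[\alpha_{20}]$. The first two equations give the assertions about $K$ and $\bar s_N$. By $\delta^2v_4=0$, the cochains $\alpha_{42}$ and $\alpha_{41}$ are cocycles, and the third equation gives the formula for $\bar s_{2N}$ with $a'=\pm[\alpha_{42}]$. Finally $\delta v_4=\alpha_{42}v_2$ in $Q/(Rv_0+Rv_1)$, so $a'\in K$.
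\end{proof}

\begin{rem}\label{twisted}
In type (V) over $\Q$, the first three cohomology groups of $F_+$ lie in degrees $0,d-1,d$. The equations for $\delta v_1,\delta v_2$ show that $\bar s_d\in\langle\alpha\otimes\alpha'\rangle$ for some $\alpha\in H^2(X;\Q)$ and $\alpha'\in H^d(X;\Q)$.
\end{rem}

Write $H^*(X)=P/J$, where $P$ is free graded-commutative (polynomial in characteristic $2$), with augmentation ideal $\bar P$ and $J\subset\bar P^2$. Lifting the entries of a relation $r$ to $P$ and multiplying them gives an element $\tilde r\in J$.

\begin{lem}\label{tor}
If $\tilde r\in\bar PJ$, then $\langle r\rangle$ lies in the subalgebra generated by $\operatorname{im}\sigma$.
\end{lem}

\begin{proof}
Subtract an element of $\bar P\otimes J$ from the lifted tensor so that its product is zero in $P$. It still lifts $r$. The kernel of $\bar P\otimes_P\bar P\to\bar P$ is $\mathrm{Tor}_2^P(\F,\F)$, which is spanned by commutators.
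\end{proof}

We now recall what we need about $G=F_4,E_6,E_7,E_8$ (\emph{cf.} \cite{MT}, \cite{Mi}). Subscripts denote degrees.

\smallskip\noindent
\emph{Mod $2$.}
\begin{align*}
H^*(E_6)&=\F_2[x_3]/(x_3^4)\otimes\Lambda(x_5,x_9,x_{15},x_{17},x_{23}),\\
H^*(E_7)&=\F_2[x_3,x_5,x_9]/(x_3^4,x_5^4,x_9^4)\otimes\Lambda(x_{15},x_{17},x_{23},x_{27}),\\
H^*(E_8)&=\F_2[x_3,x_5,x_9,x_{15}]/(x_3^{16},x_5^8,x_9^4,x_{15}^4)\otimes\Lambda(x_{17},x_{23},x_{27},x_{29}),
\end{align*}
with $x_5=\Sq^2x_3$, $x_9=\Sq^4x_5$, $x_{17}=\Sq^8x_9$, $x_{23}=\Sq^8x_{15}$ and $x_{27}=\Sq^4x_{23}$.

\smallskip\noindent
\emph{Mod $3$.} For $F_4,E_6,E_7$ the ring is the tensor product of $\F_3[x_8]/(x_8^3)$ with an exterior algebra on $x_3,x_7$ and higher odd generators, none of degree $23$. Further,
$$H^*(E_8)=\F_3[x_8,x_{20}]/(x_8^3,x_{20}^3)\otimes\Lambda(x_3,x_7,x_{15},x_{19},x_{27},x_{35},x_{39},x_{47}),$$
with $\PP^1x_3=x_7$, $\beta x_7=x_8$ and $\PP^3x_8=x_{20}$.

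\smallskip\noindent
\emph{Mod $5$ and $7$.} The rings are exterior, with generators in the same degrees as over $\Q$, except for
$$H^*(E_8;\F_5)=\F_5[x_{12}]/(x_{12}^5)\otimes\Lambda(x_3,x_{11},x_{15},x_{23},x_{27},x_{35},x_{39},x_{47}),$$
where $\beta x_{11}=x_{12}$. Whenever the generator $x_i$ is present,
\begin{equation}\label{powers}
\PP^1x_i\ \text{is indecomposable for}\ \begin{cases}p=5,& i=3,9,15,19,27,39,\\ p=7,& i=11,47.\end{cases}
\end{equation}

\smallskip\noindent
\emph{Primitives} (\cite{Ka}). The primitive elements of $H^*(\Omega G;\F_p)$ have a basis consisting of the suspensions $\sigma x$ of the odd-degree generators, and the transpotences $\varphi x\in\langle x^{h-1}\otimes x\rangle$ of the generators of height $h>2$. The degree of $\varphi x$ is $h|x|-2$.
\smallskip

Say that a class \emph{contains a power of} the generator $x$ if it remains non-zero when all other generators are set to zero.

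\begin{lem}\label{height}
Let $G$ have a splitting of type (I), (II) or (III), with $\bar s_d$ primitive and non-zero mod $p$. Assume that $(G,d,p,x)$ is one of
$$(F_4,E_6,E_7\text{ or }E_8;\,22,3,x_8),\quad (E_7;34,2,x_9),\quad (E_8;58,3,x_{20}),\quad (E_8;58,5,x_{12}).$$
Then the type is not (III). In type (I), both $u_+$ and $u_-$ contain a power of $x$. In type (II) with $u_+=0$, one of $u_-$ and $a$ contains a power of $x$.
\end{lem}

\begin{proof}
There is no generator of degree $d+1$, so $\bar s_d$ is not a suspension. This excludes type (III). The space $\operatorname{im}\sigma$ consists of primitives and is closed under $p$-th powers. By Milnor--Moore (\cite{MM}), it is the whole space of primitives of the Hopf subalgebra that it generates. So $\bar s_d$ is not in that subalgebra.

By Lemma \ref{tor}, the relation $r$ given by Lemma \ref{model} has $\tilde r\notin\bar PJ$. The only defining relation of degree $d+2$ is a power of $x$. That power therefore occurs in $\tilde r$, and the assertions follow.
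\end{proof}

\subsection{The group $E_7$}

\begin{prop}\label{e7}
Let $E_7$ have a splitting of type (I), (II) or (III) with $d=34$, such that $I_\pm(E_7;\Z)$ vanish in degrees $1,\dots,33$. Then $\bar s_{34}=0$ mod $2$.
\end{prop}

\begin{proof}
Suppose not. Put $X=E_7$ and $B=B_+$, use coefficients $\F_2$, and let $K$ be as in Lemma \ref{model}. Since $\sigma u_\pm\in I_\mp$, a Thom class of degree at most $34$ is decomposable. The Adem relations give
$$\Sq^1x_3=0,\quad \Sq^1x_5=x_3^2,\quad \Sq^1x_9=x_5^2,\quad \Sq^2x_5=\Sq^2x_9=0 .$$

\medskip\noindent
\textbf{Assertion 1:} $x_9^2\in K$.
\smallskip

By Lemma \ref{height} the type is (I) or (II). In type (I), both $u_\pm$ contain a power of $x_9$ and are decomposable. So $k=l=17$. In this case put $a=u_-$ and $u=0$.

In type (II) we have $k\le8$ and $9\le l\le16$. The non-zero groups $H^j(X;\Z_{(2)})$ with $0<j\le9$ are $\Z_{(2)}$ in degree $3$, on which $\sigma$ is injective, and $\Z/2$ in degrees $6$ and $9$, with reductions $x_3^2$ and $x_3^3$. We have $\Sq^4x_3^2\ne0$, $\Sq^2x_3^3\ne0$ and $H^2(X)=H^4(X)=0$. So (\ref{steenrod}) and $\sigma u_+=0$ give $u_+=0$, even over $\Z_{(2)}$. Put $u=u_-$. For degree reasons $u$ contains no power of $x_9$, so the class $a$ of Lemma \ref{model} contains $x_9^2$.

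Since $u_+=0$ over $\Z_{(2)}$, the Thom class of $\nu_+$ is the coboundary of some $t\in H^k(B_-;\Z_{(2)})$. Then $H^k(B_-)$ is spanned by $t$ and $H^k(X)$. By (\ref{thom}), $K^{18}$ is spanned by the image of $t$ and by $u\cdot H^k(X)$. So we may take for $a$ the image of $t$.

Thus in both types $K=(u,a)$ in degrees $\le26$, the class $a$ contains $x_9^2$, and $\Sq^1a=\Sq^1u=0$. The non-zero decomposable classes of degrees $10,\dots,17$ killed by $\Sq^1$ are
$$x_5^2,\quad x_3^2x_5,\quad x_3x_5^2,\quad x_3^3x_5,\quad x_5^3+x_3^2x_9,\quad x_3^2x_5^2 .$$
The classes $\Sq^4(x_3^2x_5)$, $\Sq^2(x_3x_5^2)$ and $\Sq^2(x_3^3x_5)$ are non-zero and have degree less than $18$. As $K$ is closed under squaring operations and $H^2(X)=H^4(X)=0$, this leaves
\begin{equation}\label{ulist}
u\in\{0,\ x_5^2,\ x_5^3+x_3^2x_9,\ x_3^2x_5^2\}.
\end{equation}

Write $a=x_9^2+c_1x_3x_{15}+c_2x_3^3x_9+c_3x_3x_5^3$. Then
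$$\Sq^2a=c_1(x_5x_{15}+x_3\Sq^2x_{15})+c_2x_3^2x_5x_9$$
lies in $K^{20}$, so it is a multiple of $u$. Hence $c_1=0$, and $\Sq^1a=0$ gives $c_2=c_3$. If $c_2=0$, we are done. Otherwise (\ref{ulist}) forces $u=x_5^3+x_3^2x_9$, and $x_9^2=a+x_3u$. This proves Assertion 1.

\medskip
Let $X'$ be the homotopy fibre of the map $X\to K(\Z,3)$ representing a generator. In degrees $\le27$,
$$H^*(X')=\Lambda(z_{11},z_{15},z_{19},z_{23},z_{27}),$$
with $z_{15}=\Sq^4z_{11}$, $z_{19}=\Sq^8z_{11}$, $z_{23}=\Sq^8z_{15}$ and $z_{27}=\Sq^4z_{23}$ (\cite{Kac}; see also \cite{KI}). Both $\Sq^1$ and $\Sq^2$ vanish on $z_{11}$ and $z_{15}$, so the Adem relations give
$$\Sq^8z_{19}=\Sq^{12}\Sq^4z_{11}=\Sq^4\Sq^8z_{15}=z_{27}.$$
We also need the Adem relation
\begin{equation}\label{adem}
\Sq^8\Sq^2=\Sq^2\Sq^8+\Sq^4\Sq^2\Sq^4+(\Sq^4\Sq^5+\Sq^9)\Sq^1 .
\end{equation}

Let $B'$ be the homotopy fibre of $B\to K(\Z,3)$. It fibres over $X'$ with fibre $F_+$, and $u,a$ vanish on $X'$. So in degrees $1,\dots,25$, $H^*(B')$ is spanned by
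\begin{equation}\label{basis}
z_{11},\ z_{15},\ z_{19},\ z_{23},\quad s,\ sz_{11},\ sz_{15},\quad\text{and one class of degree }17.
\end{equation}
Here $s$ has degree $l$ in type (II), and the terms with $s$ are absent in type (I).

\medskip\noindent
\textbf{Assertion 2:} $z_{19}\in\Sq^2H^{17}(B')$.
\smallskip

Let $\iota_3$, $\iota_5=\Sq^2\iota_3$ and $\iota_9=\Sq^4\iota_5$ in $H^*(B,B')$ be pulled back from $K(\Z,3)$. Let $\delta$ be the coboundary of the pair. The class $z_{11}$ transgresses to the relation $x_3^4$, so $\delta z_{11}=\iota_3^4$ and $\delta z_{19}=\iota_5^4$.

Suppose first that $u\ne x_5^2$. By Assertion 1 there is $y\in H^{17}(B')$ with $\delta y=\iota_9^2$. Then $\delta\Sq^2y=\iota_5^4$, so $\Sq^2y+z_{19}$ comes from $H^{19}(B)$. We check that this group restricts to zero on $B'$. In the Serre spectral sequence of $B\to X$, it receives contributions only from $H^{19}(X)$ and from the classes $b\otimes s_l$ with $bu=0$. The group $H^{19}(X)$ is decomposable and vanishes on the $10$-connected space $X'$. If $u$ is one of the last two classes in (\ref{ulist}), there is no non-zero $b$ of degree $19-l$ with $bu=0$. If $u=0$ in type (II), then $s_l$ extends over $B$, and its product with $b$ vanishes on $B'$ since $0<|b|\le10$. In type (I) there is no such term, as $H^2(X)=0$. Hence $z_{19}=\Sq^2y$.

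If $u=x_5^2$, then $l=9$, and there is $y\in H^9(B')$ with $\delta y=\iota_5^2$. Now $\delta\Sq^2y=\delta z_{11}$, and $H^{11}(B)$ comes from $H^{11}(X)$, which vanishes on $X'$. So $z_{11}=\Sq^2y$. By (\ref{basis}), $H^{10}(B')=H^{13}(B')=0$. Thus (\ref{adem}) gives $z_{19}=\Sq^2\Sq^8y$. This proves Assertion 2.

\medskip
Write $z_{19}=\Sq^2y$ with $y\in H^{17}(B')$. Since $H^{18}(B')=0$, (\ref{adem}) shows that, on $B'$,
$$z_{27}\in\Sq^2H^{25}(B')+\Sq^4\Sq^2H^{21}(B').$$
The only classes of (\ref{basis}) in degrees $21$ and $25$ are products $sz_j$ with $l=10$ or $14$. For these values $H^{l+2}(B')=0$, so $\Sq^2(sz_j)=(\Sq^2s)z_j=0$. Hence $z_{27}$ vanishes on $B'$.

Therefore $\sigma z_{27}\in I_+(X';\F_2)$, which is zero in degree $26$. But $X'$ is $10$-connected, so in degree $27$ the kernel of $\sigma$ consists of decomposable classes. This is a contradiction.
\end{proof}

\subsection{The symmetric space $\EI$}

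We use two known descriptions. By Ishitoya (\cite{Is}),
$$H^*(\EI;\Q)=\Q[e_8]/(e_8^3)\otimes\Lambda(e_9,e_{17}).$$
The class $e_9$ pulls back non-trivially to $E_6$, since $PSp(4)$ has no rational homotopy in degrees $8$ and $9$. Again by \cite{Is}, in degrees $\le9$ the ring $H^*(\EI;\F_2)$ agrees with
$$\F_2[y_2,y_3,y_5,y_9]/(y_3^2+y_2^3,\ y_2^2y_3,\ y_2^2y_5),\qquad y_3=\Sq^1y_2,\quad y_5=\Sq^2y_3,$$
and it has no generator of degree $12$. In particular $\sigma$ vanishes on $H^8$ and $H^{12}$ mod $2$, and $H^9(\EI;\Z_{(2)})=\Z_{(2)}$.

Next, $\EI$ has the same rank as $E_6$. Jeffrey and Mare (\cite{JM}), refining work of Bott--Samelson, Quillen and Mitchell, showed that $\Omega E_6$ is then a conjugation space whose real locus is equivalent to $\Omega\EI$. This gives a ring isomorphism
$$H^{2*}(\Omega E_6;\F_2)\cong H^*(\Omega\EI;\F_2).$$
The conjugation is a group automorphism, and its fixed subgroup is a model of $\Omega\EI$ as an $H$-space. The isomorphism is natural for equivariant maps and products (\cite{HHP}), so it also preserves coproducts. From the list of primitives of $\Omega E_6$ we conclude:
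\begin{equation}\label{primEI}
\text{the primitives of } H^*(\Omega\EI;\F_2)\text{ lie in degrees }1,2,4,5,7,8,11 .
\end{equation}
Moreover $(\sigma y_5)^2=(\sigma y_2)^8$ is non-zero, because it corresponds to $(\sigma x_3)^8=\sigma x_{17}$.

\begin{prop}\label{ei}
Let $\EI$ have a splitting such that $I_+(E_6;\Q)$ vanishes in degree $8$. Suppose that $(k,l)$ is $(4,7)$ or $(7,15)$, or that $d=16$ and the type is (I), (III) or (V). Then $I_+(\EI;\F_2)$ is trivial.
\end{prop}

\begin{proof}
Otherwise let $\bar s_j$ be the first non-zero class of positive degree. It is primitive. In all cases $l\ge7$, so (\ref{primEI}) gives $j\in\{l,N\}$ and $j\in\{7,8,11\}$.

Suppose that $j=l$, so $\sigma u_-\ne0$. This rules out $l=7$ and $l=11$. If $l=8$, then $u_-$ is an integral class of degree $9$ which is non-zero mod $2$, hence non-zero rationally. Its suspension gives a non-zero element of $I_+(E_6;\Q)$ in degree $8$, contrary to the hypothesis.

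So $j=N$, and either the type is (V) with $l=7$, or $(k,l)=(4,7)$. In the first case $w_1(\nu_-)$ is non-zero on $F_-$, which means that $s_8=\Sq^1s_7$. Then $\bar s_8=\Sq^1\bar s_7=0$, a contradiction.

In the second case $\bar s_{11}\ne0$ is not a suspension, so $u_+\ne0$ by Lemma \ref{model}(b). As $\Sq^1u_+=0$, we get $u_+=y_5+y_2y_3$. Then $I_-(\EI;\F_2)$ contains the non-zero class $(\sigma y_5)^2$ of degree $8$. But $H^8(F_-;\F_2)=0$.
\end{proof}

\subsection{The spaces $F_4/A_2^2$ and $E_6/A_2^3$}

\begin{prop}\label{three}
Let $X=G/H$ have a splitting of one of the types (I)--(V). Then $\bar s_d$ vanishes in $H^d(\Omega G;\Q)$ in each of the following cases:
\begin{enumerate}
\item[(a)] $X=F_4/A_2^2$ or $E_6/A_2^3$, $d=22$, and $(k,l)=(4,7)$ or $(7,15)$;
\item[(b)] $X=E_6/A_2^3$, $d=16$, and the type is (I), (III) or (V).
\end{enumerate}
\end{prop}

\begin{proof}
By Borel's theorem, $H^*(X;\Q)$ is the quotient of $H^*(BH;\Q)$ by the basic Weyl invariants $f_j$ of $G$. Here $f_j$ has polynomial degree $j$, and $j=2,6,8,12$ for $F_4$, while $j=2,5,6,8,9,12$ for $E_6$. Take $P=H^*(BH;\Q)/(f_2)$. Classes of positive degree on $X$ vanish on $G$. So by Lemma \ref{tor}, it suffices to show that $\bar s_d$ is a suspension, or lies in $\langle r\rangle$ with $\tilde r\in\bar PJ$.

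The $27$-dimensional representation of $E_6$ has weights
$$t_{1i}-t_{2j},\qquad t_{2i}-t_{3j},\qquad t_{3i}-t_{1j}\qquad(1\le i,j\le3),$$
where $\sum_it_{mi}=0$. Put $q_m=\frac12\sum_it_{mi}^2$ and $\xi_m=\prod_it_{mi}$. For each $m$, the power sums of the $t_{mi}$ of degrees $0,\dots,7$ are
$$3,\quad 0,\quad 2q_m,\quad 3\xi_m,\quad 2q_m^2,\quad 5q_m\xi_m,\quad 2q_m^3+3\xi_m^2,\quad 7q_m^2\xi_m .$$
Expand the power sums of the $27$ weights by the binomial theorem. Up to non-zero factors, and modulo the preceding invariants, one obtains
\begin{align*}
f_2&=q_1+q_2+q_3, & f_6&=\textstyle\sum\xi_1^2-10\sum\xi_1\xi_2-8q_1q_2q_3,\\
f_5&=\textstyle\sum(q_2-q_3)\xi_1, & f_9&=\textstyle\sum\xi_1^2(\xi_2-\xi_3)+\sum q_1^2(q_2-q_3)\xi_1,
\end{align*}
where the sums are cyclic. The case of $F_4$ is obtained by setting $t_{3i}=t_{2i}$.

(a) Consider the two real points
$$q_1=q_2=q_3=0,\qquad \xi_2=\xi_3=1,\qquad \xi_1=\xi=10\pm6\sqrt3 .$$
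Every homogeneous element of $P$ of polynomial degree prime to $3$ vanishes there. So do $f_9$ and $f_6=\xi^2-20\xi-8$. The twelfth power sum of the weights equals
$$18(\xi^4-220\xi^3+924\xi^2-220\xi+244)=-18\cdot4860\,(135\pm78\sqrt3).$$
It is non-zero, so we may take it as $f_{12}$. Since $135^2-3\cdot78^2=-27$, its two values have opposite signs.

Apply Lemma \ref{model}, noting that $u_+=0$ when $k=4$. The Thom class in $H^8(X;\Q)$ has polynomial degree $4$, so its lift vanishes at both points. If $(k,l)=(7,15)$, then $\tilde r$ vanishes there. If $(k,l)=(4,7)$, then $a'\equiv ca$ modulo $u_-$ for some $c\in\Q$, and $\tilde r$ takes the same values as $c\,\tilde a^2$, where $\tilde a$ lifts $a$. In neither case does $\tilde r$ take opposite signs. But $\tilde r\equiv\lambda f_{12}$ modulo $\bar PJ$ for some $\lambda\in\Q$, and in this degree $\bar PJ$ vanishes at both points. So $\lambda=0$.

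(b) In type (III) the class $\bar s_d$ is a suspension. The same holds in type (V) by Remark \ref{twisted}, since $H^2(X;\Q)=0$. In type (I), $\tilde r$ is a product of two elements of positive degree. So it suffices to show that
$$g=f_9+Q(q)f_5+\ell(\xi)f_6$$
is irreducible in $P$, for every quadratic form $Q$ and linear form $\ell$.

Write $g=g_3+g_1$ according to the degree in the $\xi_m$. Up to the sign of the first term,
$$g_3=(\xi_1-\xi_2)(\xi_2-\xi_3)(\xi_3-\xi_1)+\ell(\xi)\big(\textstyle\sum\xi_1^2-10\sum\xi_1\xi_2\big).$$
This is non-zero, since the quadratic form has rank $3$. So in a factorization of $g$ neither factor vanishes at $q=0$. The factors then have polynomial degrees $3$ and $6$, and one of them is a linear form $\ell'(\xi)$. It divides both $g_3$ and $g_1$.

At $q=(0,1,-1)$ we have $g_1=2Q\,\xi_1-(1+Q)(\xi_2+\xi_3)\neq0$. So the coefficients of $\xi_2$ and $\xi_3$ in $\ell'$ agree. Permuting cyclically, $\ell'$ is a multiple of $\xi_1+\xi_2+\xi_3$. On the plane $\ell'=0$ the quadratic form above equals $6\sum\xi_1^2$. Being definite, it does not divide a non-zero product of real linear forms. Hence $\ell'$ does not divide $g_3$, a contradiction.
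\end{proof}

\subsection{Proof of Theorem \ref{five}}

Let $M=\prod G_i/H_i$ be a product of copies of the five spaces, and put $G=\prod G_i$. Suppose that $M$ is homotopy equivalent to a double disk bundle. Pulling back the principal bundle $G\to M$, we see that $G$ is too. We obtain compatible splittings of $M$, $G$, each $G_i/H_i$ and each $G_i$, all with the same $k,l,d$ and the same type. By (\ref{rational}),
$$d\in\{2,8,10,14,16,18,22,26,34,38,46,58\}.$$
So the type is one of (I)--(V), and Proposition \ref{omega} applies. A non-zero primitive class on $\Omega G$ restricts non-trivially to some $\Omega G_i$. When $\omega$ is non-zero mod $p$ on $\Omega G_i$, we say that this factor \emph{detects $\omega$ at $p$}.

\medskip\noindent
\textbf{Step 1:} $d\in\{16,22,34,58\}$.

Take $p=5$ if $d\in\{2,8,14,18,26,38\}$, and $p=7$ if $d\in\{10,46\}$. On a factor that detects $\omega$ at $p$, this class is a non-zero multiple of $\sigma x_{d+1}$. Then $\PP^1\omega\ne0$ by (\ref{powers}), contrary to Proposition \ref{omega}(d).

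\medskip\noindent
\textbf{Step 2:} $d\ne16$.

Suppose that $d=16$. By Lemma \ref{four} the type is (I), (III) or (V). By Proposition \ref{omega}(c), $I_+(G;\F_2)$ contains a non-zero primitive element. So $I_+(G_i;\F_2)$ is non-trivial for some $i$, and $w\ne0$ on $\Omega G_i$ by Proposition \ref{omega}(b). Since $8$ is an exponent only of $E_6$, we have $G_i=E_6$. As $\omega$ is a non-zero rational multiple of $w$, Proposition \ref{three}(b) shows that the factor is not $E_6/A_2^3$. So it is $\EI$, and $I_+(\EI;\F_2)$ is non-trivial. This contradicts Proposition \ref{ei}.

\medskip
In the remaining cases $d\equiv2\pmod 4$, so the type is (I), (II) or (III).

\medskip\noindent
\textbf{Step 3:} $d\ne22$.

Apply Lemma \ref{height} to a factor $G_i$ that detects $\omega$ at $3$. In type (I), $8$ divides $k+1$ and $l+1$, so $(k,l)=(7,15)$. In type (II) we have $k\le5$. Then $u_+$ is a multiple of $x_3$ with $\sigma u_+=0$, so $u_+=0$. The class $a$ has degree $12$ and contains no power of $x_8$. Hence $8$ divides $l+1$, and $(k,l)=(4,7)$.

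Now take a factor that detects $\omega$ at $2$. It is not $F_4/A_2^2$ or $E_6/A_2^3$, by Proposition \ref{three}(a). It is not $\EI$, by Proposition \ref{ei}. So it is $E_7$ or $E_8$, and there $\omega=\sigma x_{23}$. Then $\Sq^4\omega=\sigma x_{27}$ is a non-zero element of $I_+$ of degree $26$, contrary to Proposition \ref{omega}(a).

\medskip\noindent
\textbf{Step 4:} $d\ne34$.

A factor that detects $\omega$ at $2$ is $E_7$ or $E_8$, and there $\omega=\varphi x_9$. The inclusion $E_7\subset E_8$ is an isomorphism on $\pi_3$. So it takes $x_3$ to $x_3$, hence $x_9$ to $x_9$ and $\varphi x_9$ to $\varphi x_9$. In either case we get a splitting of $E_7$ with $\bar s_{34}\ne0$ mod $2$. By Proposition \ref{omega}(a), this contradicts Proposition \ref{e7}.

\medskip\noindent
\textbf{Step 5:} $d\ne58$.

Only factors $E_8$ can detect $\omega$. We apply Lemma \ref{height} at the primes $3$ and $5$, possibly on different factors. In type (I), $l+1\le58$ is divisible by both $20$ and $12$, which is impossible.

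In type (II) we have $k\le14$ and $15\le l\le28$. Mod $3$, the class $u_+$ satisfies $\beta u_+=0$ and $\sigma u_+=0$. By (\ref{steenrod}), also $\PP^1u_+=\PP^3u_+=0$, since $H^4(E_8;\F_3)=H^{12}(E_8;\F_3)=0$. In degrees $1,\dots,15$, the kernel of $\sigma$ is spanned by $x_8$, $x_3x_7$, $x_3x_8$ and $x_7x_8$. These lie in different degrees, and
$$\PP^3x_8,\qquad \beta(x_3x_7),\qquad \PP^1(x_3x_8),\qquad \beta(x_7x_8)$$
are non-zero. So $u_+=0$. Since $a$ has degree $30$, Lemma \ref{height} gives $l+1=20$, and $k=10$.

Mod $5$, the class $u_+$ is now a multiple of $x_{11}$ with $\beta u_+=0$. So $u_+=0$ again, and Lemma \ref{height} says that $12$ divides $20$ or $30$. This contradiction proves Theorem \ref{five}.\hfill$\Box$

\end{document}
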